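# Cleanness and classification of character sheaves on disconnected groups

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $\mathbf k$ be an algebraically closed field of characteristic exponent $p$. Let $G$ be a reductive group over $\mathbf k$, possibly disconnected, and let $D$ be one of its connected components. Character sheaves on $D$ are the subject of Lusztig's series [L3], whose sections are numbered consecutively. The last paper of the series treats the *unipotent* character sheaves, assuming that $p\ne2$ if $G^0$ has a factor $E_8$ or $F_4$. It proves cleanness and a parity property [L3, 46.25], gives a classification [L3, 46.27], and announces an extension of the classification to all character sheaves.

We prove the following for every $p$ and every $D$.

(A) *Every cuspidal admissible complex on $D$ is clean. The admissible complexes on $D$ are exactly the character sheaves.*

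(B) *Every character sheaf on $D$ has the parity property.*

(C) *The set $\hat D$ of all character sheaves on $D$ is in bijection with the set $\mathfrak P_\gamma$ that [L3, 46.26] attaches to the dual group.*

For $D=G^0$, these results were obtained case by case in [L2], with restrictions on $p$. The restrictions were removed by Shoji [Sh], Ostrik [Os] and Lusztig [L4]; the last step used computer calculations. Thus [L4] already removes the hypothesis on $p$ from [L3, 46.25 and 46.27]. For $D\ne G^0$, the arguments of [L3, 46.3–46.6] give cleanness in some further cases, but we know of no earlier proof of (A)–(C) in general. Our proof of (A) and (B) distinguishes no cases and does not use the classification of cuspidal local systems. As far as we know, it is the first such proof valid in all characteristics, even for $D=G^0$.

The closest earlier argument is [L4, 2.2–2.3]. There, minimal length elliptic elements $w$, an affineness property and the hard Lefschetz theorem are used to place a character sheaf in a single perverse degree. We add two observations:

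- The map to $D$ attached to a suitable $w$ is smooth, and its source has an affine slice. This forces equivariant Ext groups to vanish.
- The reduction to such $w$ applies to any cuspidal complex, whether or not it is known to be a character sheaf.

The slices are those of He and Lusztig [HL]; see also [L5], and [Se] for transversality over $\mathbf C$. We construct them from the braid monoid, in the spirit of [BR]. The reduction goes back to [DL, §1] and [OR].

For (C) we start from the endoscopic description of character sheaves due to Lusztig and Yun [LY], which rests on [L6]. Its counterpart for representations has been developed in [Et], [So]. What remains is to determine how diagram automorphisms act on unipotent character sheaves, to show that certain 2-cocycles vanish, and to do the same on the dual side. The resulting bijection respects semisimple parameters and two-sided cells. It depends on choices, which are listed in 4.5.

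Section 1 proves the vanishing theorem, and §2 deduces (A) and (B). Section 3 studies diagram automorphisms, and §4 proves (C).

*Notation.* Coefficients are in $\bar{\mathbf Q}_l$, and Tate twists are omitted. We write $\mathfrak D$ for Verdier duality and ${}^pH^i$ for perverse cohomology. For a semisimple category $\mathcal C$, $\operatorname{Irr}\mathcal C$ is the set of isomorphism classes of its simple objects. If a finite group $\Omega$ acts on $\mathcal C$, then $\mathcal C^\Omega$ is the category of equivariant objects.

## Contents

1. Elliptic elements.
2. Cuspidal complexes.
3. Diagram automorphisms.
4. Classification of character sheaves.

## 1. Elliptic elements

**1.1.** Fix a pinning of $G^0$, with Borel subgroup $B=TU$ and opposite Borel subgroup $B^-\supset T$. Let $\mathcal B$ be the flag variety. Let $W$ be the Weyl group, with simple reflections $\mathbf I$, length function $l$ and longest element $w_0$. Choose $d\in D$ such that $\operatorname{Ad}(d)$ preserves the pinning, and denote by $\epsilon$ the induced automorphisms of $T$ and $W$. Put $\Delta=\dim D$.

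For $w\in W$ with representative $\dot w$, set $T_w=T\dot wd$ and $D_w=UT_wU$. Let $\mu_w:D_w\to T_w$ be the projection. The $D_w$ partition $D$. The variety
$$Z^w=\{(B',g)\in\mathcal B\times D;\ \operatorname{pos}(B',gB'g^{-1})=w\}=G^0\times^BD_w$$
is smooth of dimension $\Delta+l(w)$. Let $\pi_w:Z^w\to D$ be the second projection.

Let $\mathcal L$ be a rank one local system on $T$, of finite order prime to $p$ and fixed by $w\epsilon$. By translation we view it on $T_w$, where it is equivariant for conjugation by $T$. Then $\mu_w^*\mathcal L$ gives a local system $\tilde{\mathcal L}$ on $Z^w$. Let $\bar K^{w,\mathcal L}_D$ be the direct image on $D$ of $IC(\bar Z^w,\tilde{\mathcal L})$, normalized so that $\tilde{\mathcal L}$ is in degree $0$. The character sheaves on $D$ are the simple summands of the various ${}^pH^i(\bar K_D^{w,\mathcal L})$; see [L3, §28].

**1.2.** Let $\mathcal Z$ be the identity component of the group of central elements of $G^0$ that commute with $d$. Fix $n\ge1$ prime to $p$. The connected group
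$$M=\mathcal Z\times(G^0/\mathcal Z)$$
has dimension $\Delta$. It acts on $D$ by $(z,x):g\mapsto z^nxgx^{-1}$, on $\mathcal B$ by conjugation, and hence on $Z^w$. Put $M_B=\mathcal Z\times(B/\mathcal Z)$ and $M_T=\mathcal Z\times(T/\mathcal Z)$.

We write $\operatorname{Hom}^j(K,K')$ for the space of morphisms $K\to K'[j]$ in the bounded $M$-equivariant derived category of $D$. For perverse sheaves it vanishes when $j<0$ and is the ordinary Hom space when $j=0$.

Call $w$ *elliptic* if $w\epsilon$ fixes no nonzero vector in the real span $V$ of the coroots. The map $\mu_w$ is $M_B$-equivariant, where $M_B$ acts on $T_w$ by translation through the homomorphism
$$M_T\to T,\qquad (z,t)\mapsto z^n\,t\,(w\epsilon)(t)^{-1}.$$
For elliptic $w$ this is an isogeny. Its kernel is a finite group scheme $F$, and $T_w\cong M_T/F$. Consequently:

(a) *If $w$ is elliptic, every $M_B$-equivariant complex on $T_w$ is a direct sum of shifts of equivariant rank one local systems.*

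These local systems correspond to the characters of $F(\mathbf k)$, and they are among the $\mathcal L$ of 1.1.

**1.3.** Write $w\to w'$ if $w'$ can be reached from $w$ by steps $y\mapsto sy\epsilon(s)$, $s\in\mathbf I$, none of which increases the length. Let $y\mapsto\underline y$ be the canonical lift of $W$ to the positive braid monoid. We call $w$ *good* if it is elliptic and, for some $e\geq1$, the product
$$\underline w\ \underline{\epsilon(w)}\cdots\underline{\epsilon^{e-1}(w)}$$
is divisible on the left by $\underline{w_0}$. We need two facts. They originate in [GP], [GM], [GKP], [He], and have case-free proofs in [HN].

(a) *If $w$ is not elliptic, then $w\to w'$ for some $w'\in W_J$, where $J\subsetneq\mathbf I$ and $\epsilon(J)=J$.*

(b) *If $w$ is elliptic, then $w\to w'$ for some good $w'$.*

In case (a), [HN, Proposition 1.2] gives $w\to w'$ with $w'\epsilon$ fixing a nonzero dominant vector $v\in V$. Since $\epsilon(v)$ is also dominant, $\epsilon(v)=v=w'(v)$. We take for $W_J$ the stabilizer of $v$.

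In case (b), we have $w\to w'$ for every element $w'$ of minimal length in the twisted conjugacy class of $w$ [HN, §§3–4]. By [HN, §5], we can choose $w'$ and $e$ so that the braid displayed above, formed with $w'$, equals $\underline{w_{J_0}}^{\,e_0}\,\underline{w_{J_1}}^{\,e_1}\cdots$. Here $J_0\supset J_1\supset\cdots$, the $e_i$ are positive, and $w_J$ is the longest element of $W_J$. Since $w'$ is elliptic, every generator occurs in this braid. Hence $J_0=\mathbf I$.

**1.4.** In the rest of this section $w$ is good. We show:

(a) *There is an $M$-equivariant morphism $\phi:Z^w\to\mathcal B$ such that $\phi(B',g)$ is opposite to $B'$ and*
$$\operatorname{Lie}\phi(B',g)\subset\sum_{i\geq0}\operatorname{Ad}(g)^i\operatorname{Lie}B'.$$

Suppose that $l(xy)=l(x)+l(y)$ and $\operatorname{pos}(B_1,B_3)=xy$. There is a unique $B_2$ with $\operatorname{pos}(B_1,B_2)=x$ and $\operatorname{pos}(B_2,B_3)=y$, and it depends algebraically on $(B_1,B_3)$. Moreover
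$$\operatorname{Lie}B_2\subset\operatorname{Lie}B_1+\operatorname{Lie}B_3.\tag{b}$$
To see (b), take the three groups to be $B$ and its conjugates by $\dot x$ and $\dot x\dot y$. If $R^+$ is the set of positive roots, every negative root in $x(R^+)$ also lies in $xy(R^+)$. This gives (b).

Now start with the sequence $g^iB'g^{-i}$, $0\le i\le e$. Its successive relative positions are $w,\epsilon(w),\dots,\epsilon^{e-1}(w)$. Using fixed reduced expressions, insert Borel subgroups by the rule above until all successive positions are simple reflections. A braid move on the resulting word is realized by deleting some consecutive terms and inserting others by the same rule.

Fix a chain of braid moves ending in a word that begins with a reduced expression of $w_0$. Define $\phi(B',g)$ to be the term at the end of this initial segment. Each step is algebraic and equivariant. By (b), no step enlarges the sum of the Lie algebras. This proves (a).

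**1.5.** We show:

(a) *The morphism $\pi_w:Z^w\to D$ is smooth of relative dimension $l(w)$.*

Both varieties are smooth, so it suffices to prove that the differential is surjective at each point $(B,g)$ with $g\in D_w$. Identify the tangent space of $D$ at $g$ with $\mathfrak g=\operatorname{Lie}G^0$ by right translation, and let $E$ be the image of the differential.

Since $\{B\}\times Bg\subset Z^w$, we have $\operatorname{Lie}B\subset E$. By equivariance, $(1-\operatorname{Ad}(g))\mathfrak g\subset E$, so $E$ is stable under $\operatorname{Ad}(g)$. By 1.4(a), $E$ therefore contains the Lie algebras of two opposite Borel subgroups. Hence $E=\mathfrak g$, and (a) follows.

**1.6.** Let $\mathcal L$ be as in 1.2(a), and put
$$K_!=\pi_{w!}\tilde{\mathcal L}[\Delta+l(w)],\qquad K_*=\pi_{w*}\tilde{\mathcal L}[\Delta+l(w)].$$
We show:

(a) *For every $M$-equivariant perverse sheaf $A'$ on $D$ and every $j>0$, we have*
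$$\operatorname{Hom}^j(A',K_*)=0=\operatorname{Hom}^j(K_!,A').$$

Consider
$$X=\{g\in D_w;\ \phi(B,g)=B^-,\ \mu_w(g)=\dot wd\}.$$
It is closed in the affine variety $D_w$, hence affine.

The map $(B',g)\mapsto(B',\phi(B',g))$ sends $Z^w$ equivariantly to the variety $M/M_T$ of pairs of opposite Borel subgroups. Its fibre over $(B,B^-)$ is mapped $M_T$-equivariantly to $T_w\cong M_T/F$ by $\mu_w$. It follows that $Z^w=(M\times X)/F$. Up to universal homeomorphisms, $M\times X\to Z^w$ is thus a Galois covering with group $F(\mathbf k)$.

Let $Q$ be an $M$-equivariant perverse sheaf on $Z^w$. Its inverse image on $M\times X$ is the perverse sheaf $\bar{\mathbf Q}_l\boxtimes Q|_X$. Hence $Q|_X[-\Delta]$ is perverse on $X$. Artin's vanishing theorem [BBD, 4.1.1] gives
$$H^j_M(Z^w,Q[-\Delta])=H^j(X,Q|_X[-\Delta])^{F(\mathbf k)}=0\qquad(j>0).\tag{b}$$

By 1.5(a), the complex $Q=\mathfrak D(\pi_w^*A'[l(w)]\otimes\tilde{\mathcal L}^{-1})$ is perverse. By adjunction, $\operatorname{Hom}^j(A',K_*)$ is the left side of (b) for this $Q$. This proves the first equality in (a). The second follows by Verdier duality from the first, applied to $\mathcal L^{-1}$.

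## 2. Cuspidal complexes

**2.1.** Let $A$ be an irreducible cuspidal admissible complex on $D$ [L3, §6]. Thus $A=IC(\bar S,\mathcal E)[\dim S]$, where $S$ is an isolated stratum and $\mathcal E$ is an irreducible cuspidal local system. For a suitable $n$, which we fix, $S$ is an $M$-orbit and $\mathcal E$ is $M$-equivariant. One says that $A$ is *clean* if it vanishes on $\bar S-S$.

Let $P\ne G^0$ be a parabolic subgroup of $G^0$ with $N_DP\ne\emptyset$. Let $\operatorname{res}_PA$ be the direct image with compact support of $A|_{N_DP}$ on $N_DP/U_P$. By [L3, 23.3], cuspidality means that
$$ {}^pH^i(\operatorname{res}_PA)=0\quad\text{for all } i\ge0\text{ and all such }P.\tag{a}$$

The dual $\mathfrak DA$ is also cuspidal. Indeed, the definition in [L3, §6] requires the vanishing of groups $H^{2m}_c(Y,\mathcal E)$ for certain $Y\subset S$ with $\dim Y\le m$. Such a group is a sum of spaces of monodromy coinvariants. As $\mathcal E$ has finite monodromy, the group vanishes for $\mathcal E$ if and only if it vanishes for the dual of $\mathcal E$.

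We show:

(b) *$\operatorname{res}_PA=0$ for every $P$ as above.*

We may assume that $P\supset B$. Let $L\supset T$ be its Levi subgroup and $P^-$ the opposite parabolic subgroup. Choose an $\epsilon$-fixed cocharacter of $T$ defining $P$, and let $\mathbf k^*$ act on $D$ by conjugation through it. The fixed set is $Ld$, the attracting set is $Pd$, and the repelling set is $P^-d$. Braden's hyperbolic localization theorem ([Br], and [Ri] for étale sheaves) gives
$$\operatorname{res}_PA\cong\mathfrak D\operatorname{res}_{P^-}\mathfrak DA.$$
By (a), the left side lies in negative perverse degrees and the right side in positive ones. This proves (b). For a related use of Braden's theorem, see [BY].

**2.2.** For $g\in D$, the following conditions are equivalent:
$$H^*_c(Ug,A)=0,\qquad H^*_c(UgU,A)=0,\qquad H^*_c(gU,A)=0.$$
Indeed, the map $U\times Ug\to UgU$, $(u,x)\mapsto uxu^{-1}$, is an affine space bundle, and the inverse image of $A$ under it is $\bar{\mathbf Q}_l\boxtimes A|_{Ug}$. The same argument applies to $gU$.

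Say that $w\in W$ is *null* if these conditions hold for all $g\in D_w$. We show:

(a) *If $J\subsetneq\mathbf I$ is $\epsilon$-stable, every $w\in W_J$ is null.*

(b) *Some element of $W$ is not null.*

In (a), let $P\supset B$ be the parabolic subgroup of type $J$. For $g\in D_w$, the set $Ug$ is a union of $U_P$-cosets in $N_DP$. So (a) follows from 2.1(b).

For (b) we use an argument of [MV]. Let $\tilde{\mathcal N}=\{(u,B');\ u\in U_{B'}\}$, and let $\Sigma$ be the direct image of the constant sheaf under the Springer map $\tilde{\mathcal N}\to G^0$. Suppose that all elements are null, and fix $g\in D$. By equivariance, $H^*_c(U_{B'}g,A)=0$ for every $B'$. Projecting $\tilde{\mathcal N}$ to $\mathcal B$, we obtain
$$H^*_c(G^0,\Sigma\otimes r_g^*A)=0,\qquad\text{where } r_g(x)=xg.$$
But $\Sigma$ has a shift of the skyscraper sheaf at $1$ as a direct summand. Hence the stalk of $A$ at $g$ is zero. As $g$ was arbitrary, $A=0$, a contradiction.

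**2.3.** Let $s\in\mathbf I$ and $w\in W$. We show:

(a) *If $l(sw)<l(w)$ and both $sw$ and $sw\epsilon(s)$ are null, then $w$ is null.*

(b) *If $l(w\epsilon(s))<l(w)$ and both $w\epsilon(s)$ and $sw\epsilon(s)$ are null, then $w$ is null.*

For (a), let $g\in T_w$ and write $g=\dot sg'$ with $g'\in T_{sw}$. Let $U_s\subset U$ be the root subgroup of $s$. The map
$$U_s\times Ug'U\to UgU,\qquad(u,x)\mapsto u\dot sx,$$
is an isomorphism. Conjugation by $u\dot s$ takes $xu\dot s$ to $u\dot sx$. By equivariance, $H^*_c(UgU,A)$ is therefore the compactly supported cohomology of the inverse image of $A$ under $(u,x)\mapsto xu\dot s$.

This last map is an affine line bundle over $Y=Ug'U\dot s$. So it suffices to prove that $H^*_c(Y,A)=0$. Now $Y$ is a union of cosets $Ux$ contained in
$$D_{sw}\dot s\subset D_{sw}\cup D_{sw\epsilon(s)}.$$
Each of these cosets has $H^*_c(Ux,A)=0$. The Leray spectral sequence of $Y\to U\backslash Y$ proves (a). Interchanging left and right proves (b).

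We deduce:

(c) *Among the non-null elements of smallest length there is a good one.*

Let $\mathcal W$ be the set of non-null elements of smallest length. It is nonempty by 2.2(b). Let $w\in\mathcal W$, and suppose that $w'=sw\epsilon(s)$ satisfies $w'\ne w$ and $l(w')\le l(w)$. By the exchange condition, one of $sw$ and $w\epsilon(s)$ is shorter than $w$, and hence null. By (a) or (b), $w'$ is not null, so $w'\in\mathcal W$.

Thus $\mathcal W$ is stable under $\to$. By 1.3(a) and 2.2(a), its elements are elliptic. Now (c) follows from 1.3(b).

**Proposition 2.4.** *Let $A$ be as in 2.1.*

(a) *There exist an elliptic $w$ and an $\mathcal L$ such that $A[-\Delta-l(w)]$ is a direct summand of $\bar K_D^{w,\mathcal L}$ in the $M$-equivariant derived category. In particular, $A$ is a character sheaf.*

(b) *For every $M$-equivariant perverse sheaf $A'$ on $D$ and every $j\ne0$, we have $\operatorname{Hom}^j(A,A')=0=\operatorname{Hom}^j(A',A)$.*

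(c) *$A$ is clean.*

Choose $w$ as in 2.3(c). Since $w$ is not null, $\mu_{w!}(A|_{D_w})\neq0$. By 1.2(a), some equivariant rank one local system $\mathcal L$ on $T_w$ occurs, with a shift, as a summand of this complex.

Define $K_!$ and $K_*$ as in 1.6, and put $\bar K=\bar K_D^{w,\mathcal L}[\Delta+l(w)]$. As $\mu_w$ is smooth, adjunction gives, up to a shift of degrees,
$$\operatorname{Hom}^*(A,K_*)=\operatorname{Hom}^*_{M_B}(A|_{D_w},\mu_w^*\mathcal L)=\operatorname{Hom}^*_{M_B}(\mu_{w!}(A|_{D_w}),\mathcal L)\ne0.\tag{d}$$

We claim that the canonical maps $K_!\to\bar K\to K_*$ induce isomorphisms
$$\operatorname{Hom}^*(A,K_!)\cong\operatorname{Hom}^*(A,\bar K)\cong\operatorname{Hom}^*(A,K_*).\tag{e}$$
Let $q:D\to U\backslash D$ be the quotient map. For an $M_B$-equivariant complex $E$ on $U\backslash D$, we may view $q^*E$ as an $M$-equivariant complex on $\mathcal B\times D$. Let $\Psi(E)$ be its direct image on $D$. Since $q$ is smooth, we have, up to a shift,
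$$\operatorname{Hom}^*(A,\Psi(E))=\operatorname{Hom}^*_{M_B}(q_!A,E).$$

The local system $\mu_w^*\mathcal L$ descends to $U\backslash D_w$. Up to a common shift, $K_!$, $\bar K$ and $K_*$ are the images under $\Psi$ of its extension by zero, its intermediate extension and its direct image. The cones of the two maps are therefore of the form $\Psi(E)$, with $E$ supported on the closed set $\bigcup_{y<w}U\backslash D_y$. On this set $q_!A$ vanishes, because all $y<w$ are null. This proves (e).

By (d), (e) and 1.6(a), the space $\operatorname{Hom}^*(A,\bar K)$ is nonzero and vanishes in positive degrees.

The decomposition theorem and the relative hard Lefschetz theorem ([BBD], and [BL] for the equivariant form) show that $\bar K$ is a direct sum of shifted simple perverse sheaves. They also show that $A_1[i]$ is a summand if and only if $A_1[-i]$ is. Hence there are a simple perverse sheaf $A_1$ and integers $i,m\ge0$ such that $A_1[-i]$ is a summand of $\bar K$ and $\operatorname{Hom}^m(A,A_1)\ne0$.

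Then $\operatorname{Hom}^{m+i}(A,\bar K)\ne0$, which forces $m=i=0$. So $A\cong A_1$ is a summand of $\bar K$. This proves (a).

By (e), the inclusion $A\to\bar K$ factors through $K_!$. Hence $A$ is also a direct summand of $K_!$. Now 1.6(a) gives $\operatorname{Hom}^j(A,A')=0$ for $j>0$. Applying this to $\mathfrak DA$ and dualizing, we obtain the rest of (b).

Finally, let $\iota:\bar S-S\to D$ be the inclusion. The complex $\iota_*\iota^*A$ is a successive extension of shifts of simple equivariant perverse sheaves, none isomorphic to $A$. By (b),
$$\operatorname{End}(\iota^*A)=\operatorname{Hom}^0(A,\iota_*\iota^*A)=0.$$
Thus $\iota^*A=0$, and (c) is proved.

**2.5.** We recall the following results from [L3].

(a) Every character sheaf is admissible (§30). Every irreducible admissible complex $A$ on $D$ is a direct summand of $\operatorname{ind}_{D'}^D(A_0)$. Here $D'=N_DP/U_P$ for a parabolic subgroup $P\supset B$ of some $\epsilon$-stable type $J$, and $A_0$ is an irreducible cuspidal admissible complex on $D'$ (6.7, 27.2).

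(b) In this situation, if $A_0$ is a character sheaf, then
$$\operatorname{codim}\operatorname{supp}A=\operatorname{codim}\operatorname{supp}A_0\equiv|J_\epsilon|\pmod 2,$$
where $J_\epsilon$ is the set of $\epsilon$-orbits on $J$ (44.8).

(c) Suppose that the cuspidal character sheaves on all the components $N_DP/U_P$ are clean. Then the parity of an integer $i$ such that a character sheaf $A$ occurs in some ${}^pH^i(\bar K^{w,\mathcal L}_D)$ depends only on $A$.

Statement (c) is 35.17(a). It is formulated there for the complexes attached to sequences of simple reflections. These contain the $\bar K_D^{w,\mathcal L}$ as direct summands, by the argument of 44.9(b).

**Theorem 2.6.** *Let $p$ and $D$ be arbitrary.*

(a) *Every irreducible cuspidal admissible complex on $D$ is clean. In particular, every cuspidal character sheaf on $D$ is clean.*

(b) *A simple perverse sheaf on $D$ is admissible if and only if it is a character sheaf.*

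(c) *If a character sheaf $A$ occurs in ${}^pH^i(\bar K_D^{w,\mathcal L})$, then $i\equiv\dim\operatorname{supp}A\pmod2$.*

Part (a) is 2.4(c).

Let $A$ be admissible, and take $P,J,D',A_0$ as in 2.5(a). By 2.4(a) for $D'$, there are $y\in W_J$, elliptic in $W_J$, and $\mathcal L'$ such that $A_0[-\dim D'-l(y)]$ is an equivariant summand of $\bar K_{D'}^{y,\mathcal L'}$. Base change, as in [L3, 44.10], gives
$$\operatorname{ind}_{D'}^D(\bar K_{D'}^{y,\mathcal L'})=\bar K_D^{y,\mathcal L'}[2\dim U_P].$$
Hence $A$ occurs in ${}^pH^{\Delta+l(y)}(\bar K_D^{y,\mathcal L'})$. Together with 2.5(a), this proves (b).

On the span of the coroots of $J$, the transformation $y\epsilon$ has finite order and no eigenvalue $1$. Its determinant is therefore $(-1)^{|J|}$. The determinant of $\epsilon$ on this space is $(-1)^{|J|-|J_\epsilon|}$. So $l(y)\equiv|J_\epsilon|\pmod2$, and 2.5(b) gives
$$\Delta+l(y)\equiv\dim\operatorname{supp}A\pmod 2.$$
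Thus (c) holds for one occurrence of $A$. By (a), applied to all $N_DP/U_P$, and 2.5(c), it holds for every occurrence. The theorem is proved.

## 3. Diagram automorphisms

**3.1.** In this section $H$ is a pinned semisimple adjoint group over $\mathbf k$, and $\Gamma$ is its group of pinned automorphisms. Let $\mathbb H$ be the pinned adjoint group over $\mathbf C$ with the dual root system, so that $\operatorname{Aut}\mathbb H=\mathbb H\rtimes\Gamma$. Fix $\sigma\in\Gamma$, with centralizer $\Gamma_\sigma$.

Let $\mathcal U_\sigma$ be the category of finite direct sums of unipotent character sheaves on the component $H\sigma$ of $H\rtimes\Gamma$.

For a special unipotent element $u\in\mathbb H$, let $\bar A(u)=Z_{\mathbb H}(u)/I_u$ be the canonical quotient of [L1, 13.1]. The subgroup $I_u$ is normal in the centralizer of $u$ in $\operatorname{Aut}\mathbb H$. Let $Y_\sigma$ be the set of pairs $(u,x)$, where $u$ is special and $x$ is an $I_u$-coset of elements of $\mathbb H\sigma$ centralizing $u$. This is a finite union of homogeneous spaces for $\mathbb H$. Let $\mathcal V_\sigma$ be the category of $\mathbb H$-equivariant local systems on $Y_\sigma$ such that $I_u$ acts trivially on the stalk at each $(u,x)$.

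Both categories are semisimple, and $\Gamma_\sigma$ acts on both by conjugation. They decompose as
$$\mathcal U_\sigma=\bigoplus_{\mathbf c}\mathcal U_{\sigma,\mathbf c},\qquad\mathcal V_\sigma=\bigoplus_{\mathbf c}\mathcal V_{\sigma,\mathbf c},$$
where $\mathbf c$ runs over the $\sigma$-stable two-sided cells of the Weyl group of $H$. The first decomposition is that of [L3, 44.19]. The second uses the special class attached to $\mathbf c$ by the Springer correspondence. Both are compatible with the action of $\Gamma_\sigma$.

The classification [L3, 46.27(a)], with the restriction on $p$ removed by [L4, 3.10], states:

(a) *There is a bijection $\operatorname{Irr}\mathcal U_\sigma\leftrightarrow\operatorname{Irr}\mathcal V_\sigma$ which preserves cells.*

Call a simple object of either category *linearizable* if it admits an equivariant structure for its stabilizer in $\Gamma_\sigma$.

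**Proposition 3.2.** (a) *The bijection in 3.1(a) can be chosen to commute with $\Gamma_\sigma$.*

(b) *Every simple object of $\mathcal U_\sigma$ and of $\mathcal V_\sigma$ is linearizable.*

The proof occupies 3.3–3.6.

**3.3.** For a simple object $E$ of either category, let $\Gamma_E\subset\Gamma_\sigma$ be its stabilizer. The pairs consisting of an element $\tau\in\Gamma_E$ and an isomorphism $\tau^*E\cong E$ form a central extension $\tilde\Gamma_E$ of $\Gamma_E$ by $\bar{\mathbf Q}_l^*$. This extension splits exactly when $E$ is linearizable. We show:

(a) *The element $\sigma$ belongs to $\Gamma_E$ and lifts to a central element of $\tilde\Gamma_E$.*

For $y=h\sigma\in H\sigma$ we have $\sigma y\sigma^{-1}=h^{-1}yh$. If $E\in\mathcal U_\sigma$, restrict its $H$-equivariant structure along the section $y\mapsto(h^{-1},y)$ of $H\times H\sigma\to H\sigma$. This gives an isomorphism $\theta_E:\sigma^*E\cong E$.

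If $E\in\mathcal V_\sigma$ and $y=(u,x)\in Y_\sigma$, choose $h\sigma\in x$. This element fixes $y$, so $h^{-1}$ carries $y$ to $\sigma(y)$. It induces an isomorphism of stalks $E_y\cong E_{\sigma(y)}$. The isomorphism is independent of the choice, because $I_u$ acts trivially. These isomorphisms are compatible with the action of $\mathbb H$, and again give $\theta_E:\sigma^*E\cong E$.

In both cases $\theta_E$ is natural in $E$, and $\tau^*\theta_E=\theta_{\tau^*E}$ for $\tau\in\Gamma_\sigma$. So $(\sigma,\theta_E)$ commutes with every element of $\tilde\Gamma_E$. This proves (a).

**3.4.** Assume that $H$ is simple and $\sigma=1$. We show:

(a) *Every bijection as in 3.1(a) commutes with $\Gamma$.*

We may assume that $\Gamma\ne1$. Let $\mathbf c$ be a cell, and let $u$ lie in the corresponding special class. If $\bar A(u)=1$, both categories attached to $\mathbf c$ have a single simple object, and compatibility with $\Gamma$ is automatic.

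Suppose that $\bar A(u)\ne1$. Then $H$ has type $D_n$ or $E_6$, and $\Gamma$ fixes each irreducible Weyl group representation in the family of $\mathbf c$:

- In type $D_n$, $n\ge5$, only the representations with degenerate symbols are moved, and each of these is a family by itself.
- In type $D_4$, the family consists of the unique irreducible representations of degrees $2$, $6$ and $8$.
- In type $E_6$, the diagram automorphism is inner on the Weyl group.

In particular $\Gamma$ fixes $\mathbf c$. It suffices to prove that $\Gamma$ acts trivially on $\operatorname{Irr}\mathcal V_{1,\mathbf c}$ and on $\operatorname{Irr}\mathcal U_{1,\mathbf c}$.

The first set consists of the conjugacy classes of pairs $(x,\rho)$, with $x\in\bar A(u)$ and $\rho$ an irreducible representation of its centralizer. The action of $\Gamma$ factors through the outer automorphism group of $\bar A(u)$. In types $D_4$ and $E_6$, the group $\bar A(u)$ is $S_2$ or $S_3$, which has no outer automorphisms. In type $D_n$, $n\geq5$, the component group of the centralizer of $u$ in $O_{2n}$ is abelian. So the action is trivial in all cases.

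Now let $A\in\operatorname{Irr}\mathcal U_{1,\mathbf c}$ and $\tau\in\Gamma$. For each representation $E$ in the family, let $R_E$ be the virtual perverse sheaf of [L3, 44.6]. Since $\tau$ fixes $E$, the sheaves $A$ and $\tau^*A$ have the same multiplicity in $R_E$.

By [L2, 23.1], these multiplicities form, up to a common sign, the part of a row of the Fourier matrix lying in the columns indexed by the $E$. The column of the special representation is positive. So $A$ and $\tau^*A$ give the same partial row.

In type $D_n$, the rows are a constant times the distinct characters of an $\mathbf F_2$-vector space, and the columns indexed by the $E$ span this space [L1, 4.6]. The partial rows are therefore distinct. In type $E_6$, the matrices for $S_2$ and $S_3$ in [L1, §4] show that the partial rows are distinct, except for those of the two cuspidal unipotent character sheaves.

To separate these two sheaves we use an invariant also used in [Os]. Let $g$ lie in the open orbit of the support of one of them. Then $g$ acts on the stalk at $g$ by a scalar. This scalar is preserved by automorphisms of $H$ and inverted by Verdier duality.

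By the description of these sheaves in [L2, 20.3] and [Sh], the scalar is a primitive cube root of $1$. Indeed, for $p\ne3$ the semisimple part of $g$ has connected centralizer of type $A_2^3$ and acts by such a root, while the unipotent part acts trivially. For $p=3$, the element $g$ is regular unipotent and generates the component group of its centralizer. This group has order $3$ and acts nontrivially.

Since duality preserves the pair of sheaves, their two scalars are distinct. Hence $\tau$ fixes both sheaves. This proves (a).

**3.5.** Assume that $\sigma$ permutes the $k$ simple factors of $H$ transitively. Let $H_0$ be one of them, $\Gamma_0\subset S_3$ its group of pinned automorphisms, and $\sigma_0\in\Gamma_0$ the restriction of $\sigma^k$. The group $\Gamma_\sigma$ is generated by $\sigma$ and a diagonal copy of the centralizer of $\sigma_0$ in $\Gamma_0$.

If $\sigma_0\ne1$, that centralizer is $\langle\sigma_0\rangle$, so $\Gamma_\sigma=\langle\sigma\rangle$. By 3.3(a), this group acts trivially on both sets of simple objects. So 3.2(a) holds.

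If $\sigma_0=1$, then $\Gamma_\sigma=\langle\sigma\rangle\times\Gamma_0$, and again $\sigma$ acts trivially on both sets. Consider the map $H\sigma\to H_0$ sending $y$ to the $H_0$-component of $y^k$. It commutes with $\Gamma_0$. By [L3, 45.11], it induces a bijection on unipotent character sheaves, compatible with cells.

Similarly, send $(u,x)\in Y_\sigma$ to the pair of $\mathbb H_0$-components of $u$ and $x^k$. This identifies $\mathcal V_\sigma$ with the category $\mathcal V_1$ for $H_0$, compatibly with $\Gamma_0$ and with cells. Indeed, after conjugation $u=(u_0,\dots,u_0)$, and the map identifies the classes and centralizers for cyclically twisted conjugation on $\bar A(u_0)^k$ with those for ordinary conjugation on $\bar A(u_0)$. Now 3.2(a) follows from 3.4(a).

In both cases, $\Gamma_E/\langle\sigma\rangle$ is a subgroup of $S_3$ for every simple object $E$. Rescale the central lift in 3.3(a) so that it has the same order as $\sigma$. Dividing by the subgroup it generates shows that $\tilde\Gamma_E$ is pulled back from a central extension of $\Gamma_E/\langle\sigma\rangle$ by $\bar{\mathbf Q}_l^*$. The latter extension splits, because all Sylow subgroups of $S_3$ are cyclic. This proves 3.2(b) in the present case.

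**3.6.** In general, $(H,\sigma)$ is a product of pairs $(H_j,\sigma_j)$ as in 3.5. Identify those factors that are isomorphic as pinned groups with automorphism. Then $\Gamma_\sigma$ is a product of wreath products $\Gamma_{\sigma_j}\wr S_{m_j}$.

The simple objects of both categories are the external products of simple objects for the factors. For $\mathcal U_\sigma$ this is [L3, 45.9]. For $\mathcal V_\sigma$ it follows from the multiplicativity of the canonical quotient. Taking the product of the bijections of 3.5, with the same bijection on identified factors, gives 3.2(a).

Let $E=\boxtimes_jE_j$ be simple. After applying an element of $\Gamma_\sigma$, we may assume that two objects $E_j$ on identified factors are equal whenever they lie in the same $\Gamma_{\sigma_j}$-orbit. Then $\Gamma_E$ is a product of groups $\Gamma_{E_j}\wr S_m$. The linearizations of the $E_j$ from 3.5, together with the permutation isomorphisms of the external product, give a linearization of $E$. Proposition 3.2 is proved.

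## 4. Classification of character sheaves

**4.1.** We return to the setting of 1.1. Let $r$ be the order of $\operatorname{Ad}(d)$ on $G^0$. As a variety with $G^0$-action, $D$ depends only on $\operatorname{Ad}(d)$. So we may assume that $G=G^0\rtimes\mathbf Z/r$.

Let $\mathbb G$ be the pinned complex dual group of $G^0$, with maximal torus $\mathbb T$. Let $\gamma$ be its pinned automorphism dual to $\operatorname{Ad}(d)$, and form $\tilde{\mathbb G}=\mathbb G\rtimes\mathbf Z/r$. For a group mapping to $\mathbf Z/r$, a superscript $(j)$ denotes the fibre over $j$.

An element $g\in\mathbb G$, with Jordan decomposition $g=tu$, is *special* if $t$ has finite order prime to $p$ and $u$ is special in $Z_{\mathbb G}(t)^0$. For such $g$, let $\mathcal G_g$ be the finite quotient of $Z_{\tilde{\mathbb G}}(g)$ by the kernel of
$$Z_{Z_{\mathbb G}(t)^0}(u)\to\bar A(u).$$

For a special class $C$, let $\mathfrak P_{\gamma,C}$ be the set of $\mathbb G$-conjugacy classes of triples $(g,x,\rho)$, where

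- $g\in C$;
- $x\in\mathcal G_g^{(1)}$;
- $\rho$ is an irreducible representation of the centralizer of $x$ in $\mathcal G_g^{(0)}$.

This set is nonempty exactly when $C$ is $\gamma$-stable. Put $\mathfrak P_\gamma=\bigsqcup_C\mathfrak P_{\gamma,C}$.

This is the set of [L3, 46.26], where $\rho$ is described as an equivariant local system. In that description it must be understood that the kernel above acts trivially on the stalks. The same convention is already needed for [L3, 46.27(a)] when $G=PGL_2$.

**4.2.** Fix an identification of roots of unity. The local systems $\mathcal L$ on $T$ then correspond to the elements $t\in\mathbb T$ of finite order prime to $p$, compatibly with the action of $W\rtimes\mathbf Z/r$. Let $\hat D^t$ be the set of character sheaves arising from the local system attached to $t$. The sets $\hat D^t$, for $t$ up to the action of $W$, partition $\hat D$ [L3, §§28, 32].

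Fix $t$. Let $R_t$ be the system of roots $\alpha$ with $\check\alpha(t)=1$, and let $W_t$ be its Weyl group. Let $H,\Gamma,\mathbb H$ be as in 3.1 for this root system. Thus $\mathbb H$ is the adjoint group of $Z_{\mathbb G}(t)^0$.

Let $\tilde\Omega$ be the subgroup of $W\rtimes\mathbf Z/r$ that fixes $t$ and preserves the positive roots of $R_t$. Put $\Omega=\tilde\Omega^{(0)}$. The action on the simple roots of $R_t$ gives a homomorphism $\tilde\Omega\to\Gamma$, $\beta\mapsto\bar\beta$.

For a two-sided cell $\mathbf c$ of $W_t$, let $\Omega_{\mathbf c}$ be its stabilizer in $\Omega$. Choose a set $\mathfrak B_{\mathbf c}$ of representatives for the $\Omega_{\mathbf c}$-conjugacy classes of elements of $\tilde\Omega^{(1)}$ that fix $\mathbf c$. For $\beta\in\mathfrak B_{\mathbf c}$, let $\Omega_{\mathbf c,\beta}$ be its centralizer in $\Omega_{\mathbf c}$. This group acts on $\mathcal U_{\bar\beta,\mathbf c}$ and $\mathcal V_{\bar\beta,\mathbf c}$ through $\Gamma_{\bar\beta}$.

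We use the following theorem of Lusztig and Yun [LY, §12], in the case of an automorphism of finite order.

(a) *The set $\hat D^t$ is a disjoint union of subsets $\hat D^t_{\mathbf c}$, indexed by the $\Omega$-orbits of two-sided cells of $W_t$, and there are bijections*
$$\hat D^t_{\mathbf c}\longleftrightarrow\bigsqcup_{\beta\in\mathfrak B_{\mathbf c}}\operatorname{Irr}\bigl(\mathcal U_{\bar\beta,\mathbf c}^{\Omega_{\mathbf c,\beta}}\bigr).$$

The reference is to the corrected version of [LY], where a Whittaker model is used to show that no cocycle on $\Omega$ intervenes. Three adjustments have been made in stating (a).

- The endoscopic group in [LY] has maximal torus $T$. Passing to its adjoint group $H$ does not change the unipotent character sheaves [L3, 45.7].
- We label cells as in [L3, 44.19]. The other usual labelling differs by the longest element of $W_t$ [L3, 44.18], which is fixed by $\Gamma$.
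- The theorem is proved in [LY] over the algebraic closure of a finite field. For fixed $t$, only finitely many complexes $\bar K^{w,\mathcal L}$ on $D$ and on the $H\bar\beta$ are involved. Extension of the ground field and specialization [BBD, §6] therefore give it for any $\mathbf k$.

**4.3.** The special classes of $\mathbb G$ with semisimple part conjugate to $t$ correspond to the $\Omega$-orbits of cells $\mathbf c$ of $W_t$. Write $C(t,\mathbf c)$ for the class attached to $\mathbf c$. We show:

(a) *There is a bijection*
$$\mathfrak P_{\gamma,C(t,\mathbf c)}\longleftrightarrow\bigsqcup_{\beta\in\mathfrak B_{\mathbf c}}\operatorname{Irr}\bigl(\mathcal V_{\bar\beta,\mathbf c}^{\Omega_{\mathbf c,\beta}}\bigr).$$

The component group of $Z_{\tilde{\mathbb G}}(t)$ is $\tilde\Omega$. Let $Z$ be the centre of $Z_{\mathbb G}(t)^0$. The conjugation action on $\mathbb H$ and the projection to $\tilde\Omega$ define an isomorphism
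$$Z_{\tilde{\mathbb G}}(t)/Z\ \cong\ \operatorname{Aut}(\mathbb H)\times_\Gamma\tilde\Omega\ =\ \mathbb H\rtimes\tilde\Omega.$$
Indeed, both sides are extensions of $\tilde\Omega$ by $\mathbb H$, and the map is the identity on $\mathbb H$ and on $\tilde\Omega$.

Identify the unipotent elements of $Z_{\mathbb G}(t)^0$ with those of $\mathbb H$. An element of $Z_{\tilde{\mathbb G}}(t)$ centralizes such an element $u$ if and only if its image in $\mathbb H\rtimes\tilde\Omega$ does, by uniqueness of the Jordan decomposition.

The canonical quotient is defined by representations occurring in the cohomology of a Springer fibre, on which $Z$ acts trivially. So it is the same for $Z_{\mathbb G}(t)^0$ and for $\mathbb H$. It follows that
$$\mathcal G_{tu}=Z_{\mathbb H\rtimes\tilde\Omega}(u)/I_u.$$

Hence the classes of triples $(g,x,\rho)$ with semisimple part conjugate to $t$ are the same as the irreducible $(\mathbb H\rtimes\Omega)$-equivariant local systems on
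$$\bigsqcup_{\beta\in\tilde\Omega^{(1)}}Y_{\bar\beta}$$
on whose stalks the groups $I_u$ act trivially. Such a local system lies over a single $\Omega$-orbit of pairs $(\mathbf c,\beta)$. Restricting it to a representative pair, whose stabilizer is $\Omega_{\mathbf c,\beta}$, gives (a).

**Theorem 4.4.** *Let $p$ and $D$ be arbitrary. There is a bijection*
$$\hat D\longleftrightarrow\mathfrak P_\gamma$$
*which carries $\hat D^t_{\mathbf c}$ onto $\mathfrak P_{\gamma,C(t,\mathbf c)}$ for all $t$ and $\mathbf c$.*

By 4.2(a) and 4.3(a), it suffices to give, for each $\beta\in\mathfrak B_{\mathbf c}$, a bijection
$$\operatorname{Irr}\bigl(\mathcal U_{\bar\beta,\mathbf c}^{\Omega'}\bigr)\longleftrightarrow\operatorname{Irr}\bigl(\mathcal V_{\bar\beta,\mathbf c}^{\Omega'}\bigr),\qquad\text{where }\Omega'=\Omega_{\mathbf c,\beta}.$$

Let $\mathcal C$ be either $\mathcal U_{\bar\beta,\mathbf c}$ or $\mathcal V_{\bar\beta,\mathbf c}$. Choose a representative $E$ of each $\Omega'$-orbit on $\operatorname{Irr}\mathcal C$. Since $\Omega'$ acts through $\Gamma_{\bar\beta}$, 3.2(b) provides an equivariant structure on $E$ for its stabilizer $\Omega'_E$.

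By Clifford theory, the simple objects of $\mathcal C^{\Omega'}$ are then the objects
$$\operatorname{Ind}_{\Omega'_E}^{\Omega'}(E\otimes\rho),$$
where $\rho$ runs over the irreducible representations of $\Omega'_E$. Each simple object occurs exactly once in this list.

By 3.2(a), the sets $\operatorname{Irr}\mathcal U_{\bar\beta,\mathbf c}$ and $\operatorname{Irr}\mathcal V_{\bar\beta,\mathbf c}$ are isomorphic as $\Omega'$-sets. They therefore have matching orbits and stabilizers, and the two lists correspond. The theorem is proved.

**4.5.** For $t=1$ we have $\Omega=1$, and Theorem 4.4 is [L3, 46.27(a)]. In general, once the bijections in 4.2(a) are fixed, our construction involves two kinds of choices. The first is that of the unipotent bijections in 3.2(a). The second is that of the linearizations in 3.2(b). Changing a linearization of $E$ tensors all the corresponding $\rho$ by one character of $\Omega'_E$.

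We do not single out a preferred normalization. Nor do we determine here the multiplicities of the non-unipotent character sheaves in the complexes $\bar K_D^{w,\mathcal L}$.

## References

[BBD] A. Beilinson, J. Bernstein and P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).

[BL] J. Bernstein and V. Lunts, *Equivariant sheaves and functors*, Lecture Notes in Math. 1578, Springer, 1994.

[BR] C. Bonnafé and R. Rouquier, *Affineness of Deligne–Lusztig varieties for minimal length elements*, J. Algebra 320 (2008).

[Br] T. Braden, *Hyperbolic localization of intersection cohomology*, Transform. Groups 8 (2003).

[BY] R. Bezrukavnikov and A. Yom Din, *On parabolic restriction of perverse sheaves*, Publ. RIMS 57 (2021).

[DL] P. Deligne and G. Lusztig, *Representations of reductive groups over finite fields*, Ann. of Math. 103 (1976).

[Et] A. Eteve, *Jordan decomposition, categorical traces and Deligne–Lusztig theory*, arXiv:2501.04113.

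[GKP] M. Geck, S. Kim and G. Pfeiffer, *Minimal length elements in twisted conjugacy classes of finite Coxeter groups*, J. Algebra 229 (2000).

[GM] M. Geck and J. Michel, *"Good" elements of finite Coxeter groups and representations of Iwahori–Hecke algebras*, Proc. London Math. Soc. 74 (1997).

[GP] M. Geck and G. Pfeiffer, *Characters of finite Coxeter groups and Iwahori–Hecke algebras*, Oxford Univ. Press, 2000.

[He] X. He, *Minimal length elements in some double cosets of Coxeter groups*, Adv. Math. 215 (2007).

[HL] X. He and G. Lusztig, *A generalization of Steinberg's cross-section*, J. Amer. Math. Soc. 25 (2012).

[HN] X. He and S. Nie, *Minimal length elements of finite Coxeter groups*, Duke Math. J. 161 (2012). Numbering as in arXiv:1108.0282.

[L1] G. Lusztig, *Characters of reductive groups over a finite field*, Ann. of Math. Studies 107, Princeton Univ. Press, 1984.

[L2] G. Lusztig, *Character sheaves, I–V*, Adv. Math. 56, 57 (1985), 59, 61 (1986).

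[L3] G. Lusztig, *Character sheaves on disconnected groups, I–X*, Represent. Theory 7–13 (2003–2009). Part X (§§43–46) is arXiv:0807.2618.

[L4] G. Lusztig, *On the cleanness of cuspidal character sheaves*, Moscow Math. J. 12 (2012); arXiv:1101.0752.

[L5] G. Lusztig, *On certain varieties attached to a Weyl group element*, arXiv:1012.2074.

[L6] G. Lusztig, *Non-unipotent representations and categorical centres*, arXiv:1611.08296.

[LY] G. Lusztig and Z. Yun, *Endoscopy for Hecke categories, character sheaves and representations*, Forum Math. Pi 8 (2020), e12, with corrigendum; revised version, arXiv:1904.01176.

[MV] I. Mirković and K. Vilonen, *Characteristic varieties of character sheaves*, Invent. Math. 93 (1988).

[OR] S. Orlik and M. Rapoport, *Deligne–Lusztig varieties and period domains over finite fields*, J. Algebra 320 (2008).

[Os] V. Ostrik, *A remark on cuspidal local systems*, Adv. Math. 192 (2005).

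[Ri] T. Richarz, *Spaces with $\mathbb G_m$-action, hyperbolic localization and nearby cycles*, J. Algebraic Geom. 28 (2019).

[Se] A. Sevostyanov, *Algebraic group analogues of the Slodowy slices and deformations of Poisson W-algebras*, Int. Math. Res. Not. (2011).

[Sh] T. Shoji, *Character sheaves and almost characters of reductive groups, I, II*, Adv. Math. 111 (1995).

[So] M. Solleveld, *Endoscopy for representations of disconnected reductive groups over finite fields*, arXiv:2507.16304.
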